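\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\title{A universal a priori estimate for the Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected smooth Riemannian manifold with $n\ge3$. By the theorem of Yamabe \cite{Y}, Trudinger \cite{T}, Aubin \cite{Au} and Schoen \cite{S}, the normalized total scalar curvature attains its infimum $Y(M,g)$ on the conformal class of $g$. The metrics which attain it have constant scalar curvature, and we call them \emph{minimizing}. When $Y(M,g)>0$ the class may contain many other metrics of constant scalar curvature. Up to scale, all of them have the form $\hat g=u^{\frac4{n-2}}g$, where
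\begin{equation}\label{Y}
-L_gu=n(n-2)u^{p},\qquad u>0 .
\end{equation}
Throughout, $p=\frac{n+2}{n-2}$, $L_g=\Delta_g-c_nR_g$ and $c_n=\frac{n-2}{4(n-1)}$.

Schoen \cite{S2} asked for a priori estimates for all solutions of (\ref{Y}) on manifolds not conformal to the round sphere, and obtained them in the locally conformally flat case. For general metrics they were proved by Li and Zhu \cite{LZhu} for $n=3$, by Druet \cite{Dr} for $n\le5$, by Marques \cite{Ma} and Li and Zhang \cite{LZ2} for $n\le7$, by Li and Zhang \cite{LZ2,LZ3} for $n\le11$, and by Khuri, Marques and Schoen \cite{KMS} for $n\le24$. These proofs use the positive mass theorem; see Schoen and Yau \cite{SY} and, for arbitrary dimension, Brendle and Wang \cite{BW}. For $n\ge25$ the estimates fail, by the examples of Brendle \cite{Br} and Brendle and Marques \cite{BM}.

The estimate of \cite{KMS} is locally uniform in the metric as long as the conformal class is not round (\cite[Lemma 10.1]{KMS}, \cite{dLPZ}). The same is true for minimizing metrics in every dimension (\cite{An}, \cite{Mac}). These results leave open a basic geometric question: \emph{does the geometry of $g$ control the geometry of every conformal metric of constant scalar curvature?} They give no answer when $g$ collapses, or when its class approaches the round one.

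The second degeneration is the serious one. On the round sphere solutions do concentrate, but by Obata's theorem \cite{Ob} the resulting metrics are all isometric. On a nearly round sphere solutions may still concentrate, and there is no longer a symmetry which undoes this. If $u$ concentrates at scale $\eps$, then $\hat g$ shrinks most of the sphere to size $\eps$, and the norm of the Weyl tensor there is multiplied by $\eps^{-2}$.

We answer the question affirmatively, with no exceptional conformal class. For a metric $\hat g$ of constant scalar curvature we distinguish two cases:

\smallskip
$1^\circ$. $3\le n\le24$;

$2^\circ$. $n\ge3$ and $\hat g$ is minimizing.

\begin{thm}\label{thmA}
Let $n\ge3$ and $m\ge0$ be integers and let $\Lambda=(\Lambda_0,\Lambda_1,\dots)$ be a sequence of positive numbers. There is a constant $C=C(n,m,\Lambda)$ with the following property. Let $(M^n,g)$ be closed and connected, with
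\begin{equation}\label{bg}
\operatorname{diam}(M,g)=1,\qquad |\nabla^j{\rm Rm}_g|\le\Lambda_j\quad\mbox{for all }j\ge0 .
\end{equation}
Let $\hat g$ be a metric conformal to $g$, of constant scalar curvature and diameter one, and assume $1^\circ$ or $2^\circ$. Then, for some diffeomorphism $\Phi$ of $M$,
\begin{equation}\label{main}
\Phi^*\hat g\ge C^{-1}g,\qquad \|\Phi^*\hat g\|_{C^m(M,g)}\le C .
\end{equation}
In particular the curvature of $\hat g$, and each of its covariant derivatives, is bounded in terms of $n$, $\Lambda$ and the order of differentiation.
\end{thm}

\begin{rem}
The constant is independent of the manifold, of its volume and injectivity radius, of the sign and size of $Y(M,g)$, and of the distance from the round conformal class. The range of dimensions in $1^\circ$ is optimal; see Section 5.
\end{rem}

The proof also gives a form of Schoen's compactness conjecture which includes the sphere. It says that the map from unit volume metrics of constant scalar curvature to conformal classes is sequentially proper when both are taken modulo diffeomorphisms.

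\begin{cor}\label{corA}
Let $g_i\to g$ in $C^\infty$ on a closed connected manifold, and let $\hat g_i$ be a unit volume metric of constant scalar curvature conformal to $g_i$, satisfying $1^\circ$ or $2^\circ$. Along a subsequence there are diffeomorphisms $\Phi_i$ such that $\Phi_i^*\hat g_i$ converges in $C^\infty$ to a metric of constant scalar curvature conformal to $g$.
\end{cor}

Most of the paper concerns nearly round metrics, for which we prove a stronger, quantitative result. Let $g_0$ be the round metric on $S^n$ of sectional curvature $4$, so that $u\equiv1$ solves (\ref{Y}) for $g_0$.

\begin{thm}\label{thmB}
Let $n\ge3$ and $m\ge0$. There are an integer $N$ and constants $\delta,C>0$, depending only on $n$ and $m$, such that the following holds. Let $g$ be a smooth metric on $S^n$ with $\|g-g_0\|_{C^N}\le\delta$, let $u$ solve (\ref{Y}), and assume $1^\circ$ or $2^\circ$ for $\hat g=u^{\frac4{n-2}}g$. Then, for some diffeomorphism $\Phi$,
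\begin{equation}\label{lip}
\|\Phi^*\hat g-g_0\|_{C^m}\le C\,(\max u)^{-m}\,\|g-g_0\|_{C^N}.
\end{equation}
\end{thm}

\begin{rem}
By the maximum principle, $\max u$ is bounded below. So (\ref{lip}) shows that Obata's theorem on the sphere is Lipschitz stable, with no assumption on the energy or the index of $u$ when $n\le24$. It also shows that the more a solution concentrates, the rounder its metric is. Theorem \ref{thmB} does not use the positive mass theorem. We do not know the optimal $N$, and since we argue by contradiction our constants are not explicit.
\end{rem}

The main step is Theorem \ref{thm1}. Write a nearly round conformal class in terms of a transverse traceless tensor $k$. We show that a solution can concentrate at scale $\eps$ only if $\|k\|_{L^2}$ is smaller, by a factor $\eps^{1/2}$, than a fixed higher norm of $k$. Interpolation then makes $k$ smaller than any power of $\eps$, and this outweighs the magnification of curvature described above.

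In the usual Pohozaev argument, blow-up is ruled out by the positive mass of the limit. Here the limit is round and its mass is zero, and there is no relation between $\eps$ and the size of $k$ to begin with. We replace the mass by the second variation $E$ of the total scalar curvature at the round metric defined by the bubble. The Pohozaev identity says that the derivative $P$ of $E$ under dilation is small compared with $E$. The key observation is that $P-(n-2)E$ does not see the part of the perturbation far from the bubble. After dividing by $E$ and passing to the limit, we are therefore left with a question about polynomials.

Case $1^\circ$ builds on \cite{KMS}. We use the positivity of their quadratic form, their local blow-up analysis and, for non-round limits, their compactness theorem. These results are stated in Propositions \ref{propP} and \ref{propK}. Expanding around the family of bubbles to second order in the metric goes back to Ambrosetti and Malchiodi \cite{AM} and Brendle \cite{Br}. Our two choices of gauge are versions of Ebin's slice \cite{Eb} and of the conformal normal coordinates of Lee and Parker \cite{LP}. For other results on collapsing metrics of constant scalar curvature, see Viaclovsky and Wang \cite{VW}.

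\section{Main estimates}

For $z=(\xi,\lambda)\in\R^n\times(0,\infty)$ put
$$
U_z(x)=\Big(\frac{\lambda}{\lambda^2+|x-\xi|^2}\Big)^{\frac{n-2}2},\qquad g_z=U_z^{\frac4{n-2}}|dx|^2 .
$$
Let $o=(0,1)$ and $U=U_o$. Stereographic projection identifies $g_o$ with $g_0$. Let $\cB$ be the set of solutions of (\ref{Y}) on $(S^n,g_0)$. By \cite{Ob}, each element of $\cB$ is, after a rotation, $U_{(0,\eps)}/U$ for some $\eps\in(0,1]$, which we call its \emph{scale}.

We regard trace-free symmetric tensors as endomorphisms, so that they depend only on the conformal class. On $\R^n$ they are matrix fields. We write $g_0e^k$ for the metric $g_0(e^k\cdot,\cdot)$. We say that $k$ is TT (transverse traceless) if it is trace-free and $\dv_{g_0}k=0$. Set $d=[\frac{n-2}2]$.

\begin{thm}\label{thm1}
There are an integer $N_0$ and constants $\delta,C>0$, depending only on $n$, with the following property. Let $k$ be a smooth TT tensor with $\|k\|_{C^{N_0}}\le\delta$. Let $u$ solve (\ref{Y}) for $g=g_0e^k$, and assume $1^\circ$ or $2^\circ$. If $u$ is within distance $\delta$, in $H^1(S^n)$, of an element of $\cB$ of scale $\eps$, then
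\begin{equation}\label{key}
\|k\|_{L^2}\le C\eps^{1/2}\|k\|_{C^{d+3}} .
\end{equation}
\end{thm}

We first set up the second order expansion. Write $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $D$ be the completion of $C_c^\infty(\R^n)$ in the norm $\|v\|=\|\nabla v\|_{L^2}$; division by $U$ identifies it with $H^1(S^n)$. Let $\cH$ be the space of trace-free symmetric matrix fields on $\R^n$ with
$$
\|h\|^2=\int_{\R^n}\big(|\partial h|^2+\langle x\rangle^{-2}|h|^2\big)U^2\,dx<\infty .
$$
The Christoffel symbols of $g_0$ are $O(\langle x\rangle^{-1})$. Hence, by Hardy's inequality at the point at infinity, $\cH$ is the space of trace-free symmetric $H^1$ fields on $S^n$, with an equivalent norm. Fields with compact support in $\R^n$ are dense in it.

The conformal Killing operator is
$$
(\cL X)_{ab}=\partial_aX_b+\partial_bX_a-\tfrac2n(\dv X)\delta_{ab}.
$$
As a map from vector fields to endomorphisms it is conformally invariant. For each $z$, every $h\in\cH$ has a unique $L^2(g_z)$-orthogonal decomposition $h=\pi_zh+\cL X$, where $X$ is a vector field on $S^n$ and $\dv_{g_z}\pi_zh=0$. The projection $\pi_z$ is bounded on $\cH$.

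If $h$ is trace-free, the metric $g=e^h$ on $\R^n$ has determinant one, and so
$$
R_g=-\partial_a\partial_bg^{ab}+g^{ab}\Gamma^c_{ae}\Gamma^e_{bc}.
$$
For a symmetric matrix field $T$ put
$$
S(T;u,\varphi)=\int_{\R^n}T_{ab}\,\partial_au\,\partial_b\varphi+c_n\,\partial_bT_{ab}\,\partial_a(u\varphi).
$$
The bilinear form of $-L_g$ is then
$$
A_h(u,\varphi)=S(e^{-h};u,\varphi)+c_n\int g^{ab}\Gamma^c_{ae}\Gamma^e_{bc}\,u\varphi .
$$
Its terms of order $0$, $1$ and $2$ in $h$ are
\begin{gather*}
A^0(u,\varphi)=\int\nabla u\cdot\nabla\varphi,\qquad A^1_h(u,\varphi)=-S(h;u,\varphi),\\
A^2_h(u,\varphi)=\tfrac12S(h^2;u,\varphi)+c_n\int\big(\tfrac12\partial_ah_{bc}\,\partial_bh_{ac}-\tfrac14|\partial h|^2\big)u\varphi .
\end{gather*}
Let $V,V'$ be functions with $|V|+\langle x\rangle|\nabla V|\le CU$, and likewise for $V'$. Examples are $U_z$ and its derivatives in $z$, for $z$ near $o$. Let $\varphi,\psi\in D$. The inequalities of Cauchy--Schwarz and Hardy give
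\begin{equation}\label{b1}
|A^1_h(V,\varphi)|\le C\|h\|\,\|\varphi\|,\qquad |A^2_h(V,V')|\le C\|h\|^2 .
\end{equation}
If moreover
\begin{equation}\label{small}
|h|+\langle x\rangle|\partial h|\le\eta\le1,
\end{equation}
the same inequalities give
\begin{equation}\label{b2}
\begin{aligned}
|(A_h-A^0)(\psi,\varphi)|&\le C\eta\|\psi\|\,\|\varphi\|,\\
|(A_h-A^0-A^1_h)(V,\varphi)|&\le C\eta\|h\|\,\|\varphi\|,\\
|(A_h-A^0-A^1_h-A^2_h)(V,V')|&\le C\eta\|h\|^2 .
\end{aligned}
\end{equation}
Note also that (\ref{small}) implies $\|h\|\le C\eta$.

The matrix $\partial_aU_z\partial_bU_z-c_n\partial_a\partial_b(U_z^2)$ is a multiple of the identity. Therefore
\begin{equation}\label{first}
A^1_h(U_z,U_z)=0\qquad\mbox{for all }h\in\cH\mbox{ and all }z .
\end{equation}
It is classical that the form
$$
Q_z(v,\varphi)=A^0(v,\varphi)-n(n+2)\int U_z^{p-1}v\varphi
$$
is Fredholm on $D$, and that its kernel $K_z$ is spanned by the derivatives of $U_z$ in $z$. Differentiating (\ref{first}) shows that $A^1_h(U_z,\cdot)$ vanishes on $K_z$. So there is a unique $v=v_z(h)\in K_z^\perp$ with
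\begin{equation}\label{v}
Q_z(v,\varphi)=-A^1_h(U_z,\varphi)\qquad\mbox{for all }\varphi\in D .
\end{equation}
With this $v$ define
\begin{equation}\label{E}
E_z(h)=-\big[A^2_h(U_z,U_z)+2A^1_h(U_z,v)+Q_z(v,v)\big],\qquad P_z(h)=\lambda\,\partial_\lambda E_z(h).
\end{equation}
These are bounded quadratic forms on $\cH$ which depend smoothly on $z$. By (\ref{v}) the bracket in (\ref{E}) is stationary in $v$. Hence, with $Z_z=\lambda\partial_\lambda U_z$ and $\kappa=n(n+2)(p-1)$,
\begin{equation}\label{P}
P_z(h)=-2A^2_h(U_z,Z_z)-2A^1_h(Z_z,v)+\kappa\int U_z^{p-2}Z_z\,v^2 .
\end{equation}

\begin{lem}\label{lemE}
For $h\in\cH$, with norms and derivatives taken in the metric $g_z$,
\begin{equation}\label{sv}
E_z(h)=\frac{c_n}4\int_{S^n}\big(|\nabla\pi_zh|^2+8|\pi_zh|^2\big)\,dv_{g_z}.
\end{equation}
If $h$ is TT, then $v_o(h)=0$. Moreover $E_z(h)=E_z(\pi_oh)$ and $P_z(h)=P_z(\pi_oh)$, and for $z$ near $o$
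\begin{equation}\label{coer}
\|\pi_oh\|^2\le CE_o(h),\qquad |P_z(h)-P_o(h)|\le C|z-o|\,E_o(h).
\end{equation}
\end{lem}

\pf{Proof}
By density we may take $h$ smooth on $S^n$. The metric $g_z$ is a critical point, among all metrics on $S^n$, of
$$
\mathcal S(g)=\frac12\int\big(c_nR_g-(n-2)^2\big)dv_g .
$$
For any $v$ such that $v/U_z$ is smooth on $S^n$, the bracket in (\ref{E}) is the second derivative of $\mathcal S$ along $(U_z+tv)^{\frac4{n-2}}e^{th}$. It is thus the Hessian of $\mathcal S$ at $g_z$, applied to $h+\frac{4v}{(n-2)U_z}{\rm Id}$. This tensor is the sum of $\pi_zh$, a Lie derivative of $g_z$, and a conformal variation, and the last term ranges over all conformal variations as $v$ varies.

Lie derivatives lie in the kernel of the Hessian. Conformal variations are orthogonal for the Hessian to transverse traceless ones. On $\pi_zh$ the Hessian equals minus the right side of (\ref{sv}). For these facts see \cite[Theorem 4.60]{Be}. The stationary value in $v$ is therefore given by (\ref{sv}), and the orthogonality gives $v_o(h)=0$ when $h$ is TT.

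Since $\pi_z\pi_o=\pi_z$, every $E_z$, and so every $P_z$, takes the same value on $h$ and on $\pi_oh$. The first inequality in (\ref{coer}) follows from (\ref{sv}). The second follows from the first and the smooth dependence on $z$.
\qed

The next lemma is the Pohozaev identity in the form we need. Its error is of more than second order in $h$. Put $\beta=\min\{1,\frac4{n-2}\}$.

\begin{lem}\label{lemN}
There are $\delta,C>0$, depending only on $n$, such that the following holds. Let $h\in\cH$ be smooth and satisfy (\ref{small}) with $\eta\le\delta$. Let $u\in D$ solve (\ref{Y}) for the metric $e^h$, with $\|u-U\|\le\delta$. Then there is $z$ with $|z-o|\le C\|u-U\|$ such that
\begin{gather}
\|u-U_z\|\le C\|h\|,\qquad \Big|\int u^{p+1}-\int U^{p+1}\Big|\le C\|h\|^2,\label{N1}\\
|P_z(h)|\le C\eta^\beta\|h\|^2.\label{N2}
\end{gather}
\end{lem}

\pf{Proof}
Let $U_z$ be the bubble closest to $u$ in $D$. Then $w=u-U_z$ lies in $K_z^\perp$, and $|z-o|+\|w\|\le C\|u-U\|$. The equation reads
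\begin{equation}\label{weak}
A_h(U_z+w,\varphi)=n(n-2)\int(U_z+w)^p\varphi\qquad\mbox{for all }\varphi\in D .
\end{equation}
By (\ref{b2}) and the Sobolev inequality,
$$
|Q_z(w,\varphi)+A^1_h(U_z,\varphi)|\le C\big(\eta\|h\|+\eta\|w\|+\|w\|^{1+\beta}\big)\|\varphi\| .
$$
The form $Q_z$ is invertible on $K_z^\perp$. For small $\delta$ we conclude that
\begin{equation}\label{w}
\|w\|\le C\|h\|,\qquad \|w-v_z(h)\|\le C\eta^\beta\|h\| .
\end{equation}

Let $I(h,u)=\frac12A_h(u,u)-\frac{(n-2)^2}2\int u^{p+1}$. On solutions this equals $(n-2)\int u^{p+1}$. Since $U_z$ is critical for $I(0,\cdot)$, we have $I(0,u)-I(0,U_z)=O(\|w\|^2)$. By (\ref{b1}), (\ref{b2}), (\ref{first}) and (\ref{w}), we have $I(h,u)-I(0,u)=O(\|h\|^2)$. This proves (\ref{N1}).

Now take $\varphi=Z_z$ in (\ref{weak}). The terms of order zero and one in $(h,w)$ cancel, because $U_z$ is a solution, $Z_z\in K_z$ and $A^1_h(U_z,Z_z)=0$. We have $|Z_z|\le CU_z$, and
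$$
\big|(1+t)^p-1-pt-\tfrac12p(p-1)t^2\big|\le C\big(|t|^{2+\beta}+|t|^{p+1}\big)\qquad\mbox{for }t\ge-1 .
$$
Since $2+\beta\le p+1$, H\"older's inequality and (\ref{b2}) give
$$
\Big|A^2_h(U_z,Z_z)+A^1_h(Z_z,w)-\frac\kappa2\int U_z^{p-2}Z_zw^2\Big|\le C\big(\eta\|h\|^2+\|w\|^{2+\beta}\big).
$$
Using (\ref{w}) we replace $w$ by $v_z(h)$, and (\ref{N2}) follows from (\ref{P}).
\qed

Both $E_o$ and $P_o$ feel the behaviour of $h$ near infinity. One combination of them does not.

\begin{lem}\label{lemF}
Let $F=P_o-(n-2)E_o$. If $h_i\to h$ weakly in $\cH$ and strongly in $H^1_{loc}(\R^n)$, then $F(h_i)\to F(h)$.
\end{lem}

\pf{Proof}
We have $Z_o=\frac{n-2}2U+Z'$, where $Z'=-(n-2)\langle x\rangle^{-2}U$. With $v=v_o(h)$, equation (\ref{v}) gives $E_o(h)=-A^2_h(U,U)-A^1_h(U,v)$. So, by (\ref{P}),
$$
F(h)=-2A^2_h(U,Z')-2A^1_h(Z',v)+\kappa\int U^{p-2}Z_o\,v^2 .
$$
Here $|Z'|+\langle x\rangle|\nabla Z'|\le C\langle x\rangle^{-2}U$ and $|U^{p-2}Z_o|\le C\langle x\rangle^{-4}$. As in (\ref{b1}), it follows that the region $|x|>\rho$ contributes at most $C\rho^{-2}\|h\|^2$ to these integrals.

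The functions $v_o(h_i)$ converge to $v_o(h)$ weakly in $D$, hence strongly in $L^2_{loc}$. Therefore the integrals over $|x|<\rho$ converge. Let $\rho\to\infty$.
\qed

For $s\ge2$ let $\cV_s$ be the space of trace-free symmetric matrices $H$ whose entries are homogeneous polynomials of degree $s$ and which satisfy $H(x)x=0$. Put
$$
\cV=\bigoplus_{2\le s\le d}\cV_s,\qquad \cV'=\bigoplus_{2\le s<\frac{n-2}2}\cV_s=\cV\cap\cH .
$$
We write $H^{(s)}$ for the homogeneous parts of $H\in\cV$, and $|H|_{\cV}$ for the Euclidean norm of its coefficients. The restriction on the dimension enters this section only through the following result.

\begin{prop}[Khuri--Marques--Schoen]\label{propP}
If $n\le24$, then $P_o(H)>0$ for every nonzero $H\in\cV'$.
\end{prop}

This is the positivity of the Pohozaev quadratic form proved in the Appendix of \cite{KMS}; see also \cite[Section 4]{BM2}. In Appendix B we bring $P_o$ into the form used there.

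\pf{Proof of Theorem \ref{thm1}}
Write $\alpha=\|k\|_{L^2}$ and $\eta=\|k\|_{C^{d+3}}$. We use the interpolation inequality
\begin{equation}\label{interp}
\|k\|_{C^j}\le C\|k\|_{L^2}^{1-\theta}\|k\|_{C^N}^\theta ,
\end{equation}
which holds for any $j$ and any $\theta\in(0,1)$ once $N$ is large in terms of $n$, $j$ and $\theta$. Fix $N_0\ge d+3$ so that it holds with $j=d+3$, $\theta=\frac\beta{2+\beta}$ and $N=N_0$. Then $\eta^{2+\beta}\le C\alpha^2\|k\|_{C^{N_0}}^\beta$.

Suppose that the theorem fails for this $N_0$. Then there is a sequence of counterexamples with $\delta\to0$, $\alpha>0$ and
\begin{equation}\label{contra}
\eps^{1/2}\eta/\alpha\to0 .
\end{equation}
We omit the index of the sequence and pass to subsequences freely. Since $\alpha\le C\eta$, we have $\eps\to0$. By the choice of $N_0$,
\begin{equation}\label{cubic}
\eta^{2+\beta}/\alpha^2\to0,\qquad\mbox{and hence}\qquad\eta^2/\alpha\to0 .
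\end{equation}

\pf{Step 1: normalization}
After a rotation, the function $Uu$ solves (\ref{Y}) on $(\R^n,e^k)$ and satisfies $\|Uu-U_{(0,\eps)}\|\to0$. Let $\Psi={\rm id}+X$ and $h$ be given by Lemma \ref{lemG}, so that $\Psi^*e^k$ is conformal to $e^h$. The map
$$
\varphi\mapsto(\det D\Psi)^{\frac{n-2}{2n}}\,\varphi\circ\Psi
$$
takes solutions for $e^k$ to solutions for $e^h$, and it is uniformly bounded on $D$. The field $X$ is supported in $B_1$, vanishes at $0$, and is $O(\eta)$ in $C^2$. So this map changes $\nabla U_{(0,\eps)}$ by at most $C\eta(\eps+|x|)^{-1}U_{(0,\eps)}$, and it moves $U_{(0,\eps)}$ by $O(\eta)$ in $D$.

We now rescale by $x=\eps y$ and put $h_\eps(y)=h(\eps y)$. We obtain solutions $u_\eps$ for the metrics $e^{h_\eps}$ with
\begin{equation}\label{he}
\|u_\eps-U\|\to0,\qquad |h_\eps|+\langle y\rangle|\partial h_\eps|\le C\eta .
\end{equation}
Thus Lemma \ref{lemN} applies. Moreover $h_\eps=H+r$, where $H\in\cV$ is the Taylor polynomial of degree $d$ and
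\begin{equation}\label{r}
|r|+|y||\partial r|\le C\eta(\eps|y|)^{d+1}\quad\mbox{for }|y|\le\eps^{-1},\qquad \|r\|_{C^2(B_\rho)}\le C_\rho\,\eta\,\eps^{d+1}
\end{equation}
for each fixed $\rho$.

\pf{Step 2: Case $2^\circ$}
Since $h(0)=0$, we have
$$
\|h_\eps\|^2\le C\eta^2\int\min\{\eps^2,|y|^{-2}\}\,U^2\,dy\le C\eps\eta^2 .
$$
For a minimizing solution, $Y(S^n,g)=4n(n-1)(\int u_\eps^{p+1})^{2/n}$. So (\ref{N1}) gives
$$
Y(S^n,g_0)-Y(S^n,g)\le C\eps\eta^2 .
$$
On the other hand, $g$ has the same volume as $g_0$. By (\ref{b2}), (\ref{first}) and Lemma \ref{lemE},
$$
c_n\int R_g\,dv_g=A_k(U,U)=A^0(U,U)-E_o(k)+O(\eta\|k\|^2)\le A^0(U,U)-C^{-1}\alpha^2 .
$$
Hence $Y(S^n,g_0)-Y(S^n,g)\ge C^{-1}\alpha^2$. This contradicts (\ref{contra}). From now on we assume $1^\circ$.

\pf{Step 3: the second variation controls the errors}
Let $e=E_o(h_\eps)^{1/2}$ and $k'=\pi_oh_\eps$, so that $\|k'\|\le Ce$ by (\ref{coer}). By Lemma \ref{lemG}, the field $k''(x)=k'(x/\eps)$ has the form $k+\cL Y+O(\eta^2)$ for a vector field $Y$ on $S^n$. Since $k$ is orthogonal to $\cL Y$ in $L^2(g_0)$, we get $\|k''\|_{L^2(g_0)}\ge\alpha-C\eta^2\ge\alpha/2$ from (\ref{cubic}). Also
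$$
\|k'\|^2\ge\eps^{n-2}\int\frac{|k''(x)|^2\,dx}{(\eps^2+|x|^2)^{n-1}}\ge\eps^{n-2}\int\frac{|k''(x)|^2\,dx}{(1+|x|^2)^{n}}=\eps^{n-2}\|k''\|^2_{L^2(g_0)} .
$$
Using $d+1\ge\frac{n-1}2$ and (\ref{contra}), we conclude that
\begin{equation}\label{low}
\eps^{\frac{n-2}2}\alpha\le Ce,\qquad \eta\,\eps^{d+1}/e\to0 .
\end{equation}

Let $\rho=1,2,4,\dots$ with $2\rho\le\eps^{-1}$, and let $\Omega_\rho=\{\rho<|y|<2\rho\}$. The field $H+r-k'$ is in the image of $\cL$. We apply Lemma \ref{lemK}(b) to $H(\rho\,\cdot)$ and use (\ref{r}). This gives
\begin{equation}\label{dy}
\rho^{2-n}|H(\rho\,\cdot)|_{\cV}^2\le C\int_{\Omega_\rho}\langle y\rangle^{-2}|k'|^2U^2+C\eta^2\rho^{2-n}(\eps\rho)^{2d+2}.
\end{equation}
By (\ref{r}), the right side, with a larger $C$, also bounds the contribution of $\Omega_\rho$ to $\|h_\eps\|^2$. For $\rho=1$ it bounds that of $B_1$ as well. By (\ref{he}), the region $|y|\ge(2\eps)^{-1}$ contributes at most $C\eta^2\eps^{n-2}$. We sum over $\rho$, using $2d+2>n-2$ and (\ref{low}):
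$$
\|h_\eps\|^2\le Ce^2+C\eta^2\eps^{n-2}\le Ce^2\eta^2/\alpha^2 .
$$
Let $z\to o$ be given by Lemma \ref{lemN}. Then (\ref{coer}), (\ref{N2}) and (\ref{cubic}) yield
\begin{equation}\label{P0}
e^{-2}|P_o(h_\eps)|\le C|z-o|+C\eta^{2+\beta}/\alpha^2\to0 .
\end{equation}

\pf{Step 4: passage to the limit}
By (\ref{dy}) with $\rho=1$ and (\ref{low}), the polynomials $H/e$ are bounded. So we may assume that $H/e\to H_\infty\in\cV$. By (\ref{r}) and (\ref{low}), $h_\eps/e\to H_\infty$ in $C^2_{loc}(\R^n)$.

Divide (\ref{dy}) by $e^2$, sum over finitely many $\rho$, and pass to the limit. We find that $\sum_\rho\rho^{2-n}|H_\infty(\rho\,\cdot)|_{\cV}^2$ is finite, the sum being over all dyadic $\rho\ge1$. Thus $H_\infty$ has no part of degree $\frac{n-2}2$, that is, $H_\infty\in\cV'$.

The TT fields $k'/e$ are bounded in $\cH$, so we may assume that they converge weakly to a TT field $k_\infty$. We claim that
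\begin{equation}\label{strong}
k'/e\to k_\infty\ \mbox{ in }H^1_{loc}(\R^n),\qquad k_\infty=\pi_oH_\infty .
\end{equation}
Write $(h_\eps-k')/e=\cL W$ and fix a ball $B\subset\R^n$. By Lemma \ref{lemK}(a), after subtracting conformal Killing fields we may assume that $W$ is bounded in $H^1(B)$ and converges in $L^2(B)$. The operator $\dv_{g_0}\cL$ is elliptic, and $\dv_{g_0}\cL W=\dv_{g_0}(h_\eps/e)$ converges uniformly on $B$. By interior estimates $W$ converges in $H^2_{loc}(B)$. This proves the first assertion in (\ref{strong}).

The limits of $W$ on nested balls differ by conformal Killing fields, so $H_\infty-k_\infty=\cL W_\infty$ for some $W_\infty\in H^2_{loc}(\R^n)$. In inverted coordinates, a punctured neighbourhood of infinity is the union of $2n$ open half-balls, and $\cL W_\infty$ is square integrable on each of them. By Lemma \ref{lemK}(a), $W_\infty$ is of class $H^1$ on each. Since a point is removable for $H^1$, we have $W_\infty\in H^1(S^n)$. So $\cL W_\infty$ is orthogonal to all TT fields, and (\ref{strong}) is proved.

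By Lemma \ref{lemE} and (\ref{P0}), we have $E_o(k'/e)=1$ and $P_o(k'/e)\to0$. Lemma \ref{lemF} and the weak lower semicontinuity of $E_o$ give
$$
F(k_\infty)=-(n-2),\qquad E_o(k_\infty)\le1 .
$$
Therefore
$$
P_o(H_\infty)=P_o(k_\infty)=(n-2)\big(E_o(k_\infty)-1\big)\le0 .
$$
By Proposition \ref{propP}, $H_\infty=0$. Then $k_\infty=0$ by (\ref{strong}), which contradicts $F(k_\infty)=-(n-2)$.
\qed

\section{Proof of Theorem \ref{thmB}}

We first recall what we need from the blow-up analysis of \cite{KMS}. Let $g_i$ be smooth metrics on a manifold $\Omega$ which converge to a smooth metric $g$ in $C^{N_1}_{loc}$, where $N_1=N_1(n)$ is large. Let $u_i$ solve (\ref{Y}) for $g_i$. One says that $x_i\to\bar x\in\Omega$ is an \emph{isolated blow-up point} if the $x_i$ are local maxima, $u_i(x_i)\to\infty$, and
\begin{equation}\label{iso}
u_i\le C\dist(\cdot,x_i)^{-\frac{n-2}2}\qquad\mbox{on a fixed neighbourhood of }\bar x .
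\end{equation}

\begin{prop}[Khuri--Marques--Schoen]\label{propK}
Let $3\le n\le24$.

{\rm (a)} On a fixed neighbourhood of an isolated blow-up point, $u_i$ is bounded above and below by constant multiples of $\big(\eps_i/(\eps_i^2+\dist(\cdot,x_i)^2)\big)^{\frac{n-2}2}$, where $\eps_i=u_i(x_i)^{-\frac2{n-2}}$.

{\rm (b)} Suppose in addition that $g$ is Euclidean near $\bar x=0$ and that $u_i(x_i)u_i\to a|x|^{2-n}+b(x)$ on a punctured neighbourhood of $0$, with $b$ harmonic near $0$. Then $b(0)\le0$.

{\rm (c)} If $\Omega$ is closed and connected, $Y(\Omega,g)>0$, and $(\Omega,g)$ is not conformal to the round sphere, then the $u_i$ are uniformly bounded.
\end{prop}

Part (a) combines the fact that isolated blow-up points are simple with the basic estimate at such points, and (b) is the local sign restriction; see \cite[Sections 7 and 8]{KMS} and \cite{Ma}. Part (c) is their compactness theorem for a converging sequence of metrics \cite[Section 9 and Lemma 10.1]{KMS}. Only (c) uses the positive mass theorem.

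We need the separation of blow-up points on manifolds which are not closed. The argument is Schoen's, and we include it for completeness.

\begin{lem}\label{lemS}
Let $3\le n\le24$. Along a subsequence, $u_i$ is locally bounded outside a discrete subset of $\Omega$, and each point of this subset is an isolated blow-up point.
\end{lem}

\pf{Proof}
If (\ref{iso}) holds, the Harnack inequality on spheres and the minimum principle give $u_i\le Cu_i(x_i)$ near $\bar x$. So if the $x_i$ are local maxima, then along a subsequence either $\bar x$ is an isolated blow-up point or $u_i$ is bounded near $\bar x$.

Fix a coordinate ball $B$ with compact closure in $\Omega$. The usual selection of bubbles (see \cite{LZhu}), based on the Liouville theorem of \cite{CGS}, gives finite sets $S_i\subset B$ of local maxima such that
\begin{gather}
u_i(x)^{\frac2{n-2}}\rho_i(x)\ge1\quad\mbox{for }x\in S_i,\qquad\mbox{where }\rho_i(x)=\dist(x,S_i\setminus\{x\}),\label{s1}\\
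u_i\le C\dist(\cdot,S_i\cup\partial B)^{-\frac{n-2}2}\quad\mbox{in }B .\label{s2}
\end{gather}
It suffices to show that $\rho_i(x)\ge C^{-1}\dist(x,\partial B)$ on $S_i$.

If this fails, let $x_i\in S_i$ minimize $\rho_i(x)/\dist(x,\partial B)$, so that this ratio tends to zero. Rescale about $x_i$ so that $\rho_i(x_i)$ becomes $1$, and call the rescaled solutions $w_i$. The rescaled domains exhaust $\R^n$ and the metrics converge to the Euclidean one. By the choice of $x_i$, the rescaled sets $S_i$ converge to a set $S$ whose points are at mutual distance at least $1$. The set $S$ contains $0$ and a point $y'$ with $|y'|=1$. By (\ref{s1}), $w_i\ge1$ at the two corresponding maxima.

If $w_i$ were locally bounded, its limit would be a positive entire solution with two critical points, contrary to \cite{CGS}. So, by (\ref{s2}), some point of $S$ is an isolated blow-up point. By Proposition \ref{propK}(a) and the Harnack inequality, $w_i\to0$ near every point where it is locally bounded. Hence $0$ and $y'$ are both isolated blow-up points.

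The same two facts show that $w_i(0)w_i$ converges on $\R^n\setminus S$ to a positive harmonic function $G$ with poles at $0$ and $y'$. Let $a|y|^{2-n}$ and $a'|y-y'|^{2-n}$ be its singular parts there, with $a,a'>0$. By the maximum principle $G$ is at least their sum. So the regular part of $G$ at $0$ is positive, contrary to Proposition \ref{propK}(b).
\qed

\begin{lem}\label{lemO}
Let $g_i\to g_0$ in $C^{N_1}(S^n)$, and let $u_i$ solve (\ref{Y}) for $g_i$. Assume $1^\circ$ or $2^\circ$. Then the distance from $u_i$ to $\cB$ in $H^1(S^n)$ tends to zero.
\end{lem}

\pf{Proof}
We show that $\int u_i^{p+1}dv_{g_i}\to\int U^{p+1}$. Then $u_i$ is a minimizing sequence for the Sobolev quotient of $g_0$, and the lemma follows from the concentration-compactness theorem of Lions \cite{Li}.

In Case $2^\circ$ this convergence is the continuity of the Yamabe constant. In Case $1^\circ$ we argue along subsequences. If $u_i$ is bounded, it converges to an element of $\cB$, since $\max u_i\ge C^{-1}$.

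Otherwise Lemma \ref{lemS} gives finitely many isolated blow-up points $x^j_i\to\bar x^j$, $1\le j\le J$. By Proposition \ref{propK}(a) and the Harnack inequality, $u_i(x_i^1)u_i$ converges to $\sum_ja_jG(\cdot,\bar x^j)$, where $a_j>0$ and $G$ is the Green's function of $-L_{g_0}$. Pass to the flat metric by stereographic coordinates centred at $\bar x^1$. The first term becomes a multiple of $|x|^{2-n}$, and the others are positive at $0$. By Proposition \ref{propK}(b), $J=1$. Thus $u_i$ is bounded on all of $S^n$ by a multiple of one bubble. After rescaling it converges to $U$ by \cite{CGS}, and dominated convergence finishes the proof.
\qed

\pf{Proof of Theorem \ref{thmB}}
By Lemma \ref{lemT} we may assume, at the cost of three derivatives, that $g=g_0e^k$ with $k$ TT. This changes $\max u$ by a bounded factor.

Take $N\ge\max\{N_0,N_1\}$. By Lemma \ref{lemO}, if $\|k\|_{C^N}$ is small enough then $u$ is as close as we wish to an element of $\cB$, which after a rotation is $U_{(0,\eps)}/U$. So (\ref{key}) holds. Fix $j=m+d+3$. By (\ref{key}) and (\ref{interp}),
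$$
\|k\|_{C^j}\le C\big(\eps^{1/2}\|k\|_{C^j}\big)^{1-\theta}\|k\|_{C^N}^\theta ,
$$
and therefore
\begin{equation}\label{rapid}
\|k\|_{C^j}\le C\eps^{\frac{1-\theta}{2\theta}}\|k\|_{C^N}.
\end{equation}
We choose $\theta$ so small that $\frac{1-\theta}{2\theta}\ge j+\frac{m(n-2)}2$, and then $N$ so large that (\ref{interp}) holds.

Let $\gamma$ be the conformal map $y\mapsto\eps y$ of $S^n$. In both stereographic charts $\gamma$ is a dilation, by $\eps$ or by $\eps^{-1}$. In both charts the derivatives of the matrix of $k$, up to order $j$, are bounded on all of $\R^n$ by $C\|k\|_{C^j}$. Thus
$$
\tau:=\|\gamma^*k\|_{C^j}\le C\eps^{-j}\|k\|_{C^j}\le C\eps^{\frac{m(n-2)}2}\|k\|_{C^N}.
$$
Apply Lemma \ref{lemN} to $h=\gamma^*k$ and the rescaled solution, and let $z=(\xi,\lambda)$ be the resulting point near $o$. Put $\Phi(y)=\eps(\xi+\lambda y)$. By (\ref{N1}),
$$
\Phi^*\hat g=\tilde u^{\frac4{n-2}}g_0e^{\tilde k},\qquad\mbox{with}\qquad \|\tilde k\|_{C^j}+\|\tilde u-1\|_{H^1}\le C\tau .
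$$
The integral of $\tilde u^{p+1}$ over balls of a fixed small radius is small, so Moser iteration bounds $\tilde u$. Subtracting the equations for $\tilde u$ and for $1$, and using $L^q$ and Schauder estimates, we get $\|\tilde u-1\|_{C^m}\le C\tau$. Hence $\|\Phi^*\hat g-g_0\|_{C^m}\le C\tau$.

Finally, the bound on $\tilde u$ gives $\max u\le C\eps^{-\frac{n-2}2}$. So $\tau\le C(\max u)^{-m}\|k\|_{C^N}$, and (\ref{lip}) follows.
\qed

\begin{rem}
The last bound on $\max u$, together with (\ref{rapid}), describes how Schoen's constant degenerates at the round class. For every $\sigma>0$ there are $N$ and $C$ such that, if $k\ne0$ is TT and small in $C^N$, then $\max u\le C(\|k\|_{C^N}/\|k\|_{L^2})^\sigma$ under $1^\circ$ or $2^\circ$.
\end{rem}

\section{Proof of Theorem \ref{thmA}}

Fix $n$, $m$ and $\Lambda$, and let $(M_i,g_i,\hat g_i)$ be any sequence satisfying the hypotheses. It suffices to prove (\ref{main}) along a subsequence with $C$ independent of $i$. A constant multiple of $\hat g_i$ has the form $u_i^{\frac4{n-2}}g_i$, where
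$$
-L_{g_i}u_i=\sigma\,n(n-2)u_i^p,\qquad\sigma\in\{-1,0,1\}.
$$
By (\ref{bg}) there is $r_0>0$ such that every exponential map of $g_i$ is an immersion on the ball $B_{r_0}$. Moreover the pulled back metrics on $B_{r_0}$ are uniformly equivalent to the Euclidean metric and are bounded in every $C^j$.

\pf{Step 1: bounded solutions}
Suppose that $|\sigma|\max u_i$ is bounded. By the maximum principle this is always so if $\sigma\le0$. The functions $w_i=u_i/\max u_i$ solve $-L_{g_i}w_i=\mu_iw_i^p$ with $\mu_i$ bounded. We apply the Harnack inequality in the lifted balls $B_{r_0}$, along a minimizing geodesic from a maximum point. Since the diameter is one, this gives $C^{-1}\le w_i\le1$. Schauder estimates in the same balls bound all covariant derivatives of $w_i$. Hence (\ref{main}) holds with $\Phi={\rm id}$.

From now on $\sigma=1$ and $u_i(x_i)=\max u_i\to\infty$. Let $\eps_i=u_i(x_i)^{-\frac2{n-2}}$ and $\bar u_i=u_i\circ\exp_{x_i}$. By \cite{CGS},
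\begin{equation}\label{bub}
\eps_i^{\frac{n-2}2}\bar u_i(\eps_i\,\cdot)\to U\qquad\mbox{in }C^2_{loc}(\R^n).
\end{equation}

\pf{Step 2: blow-up prevents collapse}
We claim that the injectivity radius $\iota_i$ at $x_i$ is bounded below. Suppose that $\iota_i\to0$. There are no conjugate points within distance $r_0$, so there is a geodesic loop at $x_i$ of length $2\iota_i$. Thus $\exp_{x_i}y_i=x_i$ for some $y_i$ with $|y_i|=2\iota_i$, and both $0$ and $y_i$ are maximum points of $\bar u_i$. The function $U$ has only one critical point, and it is nondegenerate. So (\ref{bub}) forces $\iota_i/\eps_i\to\infty$.

In Case $1^\circ$ we apply Lemma \ref{lemS} to $\bar u_i$ on $B_{r_0}$. It gives points $y_i'\to0$ such that $\bar u_i(y)\le C|y-y_i'|^{-\frac{n-2}2}$ near $0$. Evaluating at $0$ and at $y_i$, we get $|y_i|\le C\eps_i$, a contradiction.

In Case $2^\circ$, since $\iota_i/\eps_i\to\infty$, it follows from (\ref{bub}) that
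\begin{equation}\label{Ylow}
\liminf Y(M_i,g_i)=\liminf\,4n(n-1)\Big(\int u_i^{p+1}dv_{g_i}\Big)^{2/n}\ge Y(S^n,g_0).
\end{equation}
The constant test function gives $Y(M_i,g_i)\le C\operatorname{Vol}(M_i,g_i)^{2/n}$. So the volume is bounded below, and by Cheeger's lemma so is $\iota_i$. This is again a contradiction.

In both cases, therefore, the volume of $g_i$ is bounded below. By the Cheeger--Gromov compactness theorem (see \cite{Pe}), after passing to a subsequence and applying diffeomorphisms, we may assume that $M_i=M$ and $g_i\to g$ in $C^\infty$.

\pf{Step 3: the limit is conformally round}
In Case $2^\circ$, inequality (\ref{Ylow}) holds by (\ref{bub}), and it gives $Y(M,g)\ge Y(S^n,g_0)$. By the theorems of Aubin \cite{Au} and Schoen \cite{S}, $(M,g)$ is conformal to the round sphere.

In Case $1^\circ$, Lemma \ref{lemS}, Proposition \ref{propK}(a) and the Harnack inequality show that
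$$
u_i(x_i)\int u_i\,dv_{g_i}\le C,\qquad u_i(x_i)\int u_i^p\,dv_{g_i}\ge C^{-1}.
$$
We multiply the equation by the first eigenfunction of $-L_{g_i}$, which is comparable to a constant, and integrate. This shows that the first eigenvalue is bounded below by a positive constant. So $Y(M,g)>0$. Since $u_i$ is unbounded, Proposition \ref{propK}(c) shows that $(M,g)$ is conformal to the round sphere.

\pf{Step 4: conclusion}
We may now take $M=S^n$ and $g=e^{2f}g_0$. Theorem \ref{thmB} applies to the metrics $e^{-2f}g_i\to g_0$. It gives diffeomorphisms $\Phi_i$ such that $\Phi_i^*(u_i^{\frac4{n-2}}g_i)\to g_0$ in $C^m$. After we normalize the diameter, (\ref{main}) follows.
\qed

\pf{Proof of Corollary \ref{corA}}
We repeat the proof above for the given sequence. In the situation of Step 1, the functions $w_i$ subconverge in $C^\infty$ to a positive function. Otherwise $g$ is conformally round and Step 4 applies for every $m$. A diagonal choice of $\Phi_i$ then gives smooth convergence to a round metric conformal to $g$.
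\qed

\section{A discussion of the dimensions $n\ge25$}

We show that for $n\ge25$ the minimizing hypothesis cannot be dropped from Theorem \ref{thmA} or from Corollary \ref{corA}. By \cite{Br} and \cite{BM}, there are a smooth metric $g$ on $S^n$, not conformally flat, and solutions $u_i$ of (\ref{Y}) such that
\begin{equation}\label{ex}
\max u_i\to\infty,\qquad \int u_i^{p+1}dv_g\to\int U^{p+1}.
\end{equation}
Let $\hat g_i=u_i^{\frac4{n-2}}g$. We claim that $\operatorname{diam}(\hat g_i)^2\max|{\rm Rm}_{\hat g_i}|\to\infty$.

Suppose that this quantity is bounded along a subsequence. The volumes are bounded below, so by volume comparison the diameters are bounded below, and the curvatures are bounded. The Weyl tensors satisfy $|W_{\hat g_i}|_{\hat g_i}=u_i^{-\frac4{n-2}}|W_g|_g$. Hence $u_i\ge C^{-1}$ on a fixed open set. In addition, as in (\ref{bub}), a volume of at least $\int U^{p+1}-o(1)$ is carried by balls whose radii tend to zero. Together these contradict (\ref{ex}).

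The metrics constructed in \cite{Br} and \cite{BM} can be taken arbitrarily close to $g_0$ in any given $C^N$. So the range in $1^\circ$ is optimal for Theorem \ref{thmB} as well.

\section{Appendix A: Choices of gauge}

\begin{lem}\label{lemD}
Every trace-free symmetric matrix of polynomials of degree at most $d$ is the sum of a unique element of $\cV$ and a field $\cL X$, where $X$ is polynomial of degree at most $d+1$ and $X(0)=0$.
\end{lem}

\pf{Proof}
We treat each degree $s$ separately. For $s=0,1$, every symmetric matrix of degree $s$ has the form $\partial_aX_b+\partial_bX_a$, and there is nothing more to prove.

For $s\ge2$ it suffices to show that the map $X\mapsto(\cL X)x$, from homogeneous vector fields of degree $s+1$ to themselves, is injective. Put $f=x\cdot X$ and $\phi=\frac2n\dv X$. The equation $(\cL X)x=0$ reads
$$
sX+\nabla f=\phi\,x .
$$
Taking the inner product with $x$ gives $(2s+2)f=|x|^2\phi$. Taking the divergence then gives
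$$
\Delta(|x|^2\phi)=\big(2n+4s-s(s-1)(n-2)\big)\phi .
$$
On homogeneous polynomials of degree $s$, the operator $\phi\mapsto\Delta(|x|^2\phi)$ has eigenvalues $(2j+2)(n+2s-2j)$, $0\le2j\le s$. All of them are at least $2n+4s$. So $\phi=0$, and then $f=0$ and $X=0$.
\qed

\begin{lem}\label{lemK}
{\rm (a)} Let $\Omega\subset\R^n$ be a bounded connected Lipschitz domain. If $X$ is a distribution on $\Omega$ with $\cL X\in L^2(\Omega)$, then $X\in H^1(\Omega)$. Its distance in $H^1(\Omega)$ from the conformal Killing fields is at most $C\|\cL X\|_{L^2(\Omega)}$.

{\rm (b)} Let $\Omega=\{1<|x|<2\}$. Then $|H|_{\cV}\le C\|H-\cL X\|_{L^2(\Omega)}$ for all $H\in\cV$ and $X\in H^1(\Omega)$.
\end{lem}

\pf{Proof}
Part (a) is the trace-free Korn inequality (\cite{Re}, \cite{Da}). For $n\ge3$, every third derivative of $X$ is a linear combination of second derivatives of $\cL X$. One then applies Lions' lemma, which says that a distribution with gradient in $H^{j-1}(\Omega)$ lies in $H^j(\Omega)$ for every integer $j$ (see \cite{AG}).

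By (a), $\cL(H^1(\Omega))$ is closed in $L^2(\Omega)$. Since $\cV$ has finite dimension, (b) follows if these two spaces meet only in $0$. If $H=\cL X$, then the third derivatives of $X$ are polynomials, so $X$ is a polynomial. By Lemma \ref{lemD}, $H=0$.
\qed

\begin{lem}\label{lemG}
Let $k$ be a smooth trace-free symmetric field on $S^n$ with $\eta=\|k\|_{C^{d+3}}$ small. There is a smooth vector field $X$, supported in $B_1$, with $X(0)=0$ and $\|X\|_{C^{d+4}}\le C\eta$, which has the following property. Let $h$ be the trace-free field such that $e^h$ is conformal to $({\rm id}+X)^*e^k$. Then the Taylor polynomial of $h$ at $0$ of degree $d$ belongs to $\cV$, and
$$
|h-k-\cL X|\le C\eta^2,\qquad |h|+\langle x\rangle|\partial h|\le C\eta,\qquad \|h\|_{C^{d+3}(B_1)}\le C\eta .
$$
\end{lem}

\pf{Proof}
Consider the polynomial vector fields of degree at most $d+1$ which vanish at $0$, and fix a complement $\mathcal X$ of $\ker\cL$ among them. Take $X=\chi X_0$, where $X_0\in\mathcal X$ and $\chi$ is a fixed cutoff function equal to $1$ near $0$.

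The $d$-jet of $h$ at $0$ is a smooth function of $X_0$ and of the $d$-jet of $k$. Its derivative in $X_0$ at the origin is $\cL$. By Lemma \ref{lemD} and the implicit function theorem in finite dimensions, there is $X_0=O(\eta)$ for which this jet lies in $\cV$. The estimates follow from Taylor's formula and from $h=k$ outside $B_1$.
\qed

\begin{lem}\label{lemT}
Let $N\ge2$, and let $g$ be a smooth metric on $S^n$ sufficiently close to $g_0$ in $C^{N+3}$. There are a diffeomorphism $\Psi$, a function $f$ and a TT tensor $k$, all smooth, such that $\Psi^*g=e^{2f}g_0e^k$ and $\|f\|_{C^N}+\|k\|_{C^N}\le C\|g-g_0\|_{C^{N+3}}$.
\end{lem}

\pf{Proof}
For a small vector field $X$ let $\Psi_X(x)=\exp^{g_0}_xX(x)$, and let $k(X,g)$ be the trace-free part of $\log(g_0^{-1}\Psi_X^*g)$. Let $X$ range over the $C^{N+1,1/2}$ fields which are $L^2$-orthogonal to the conformal Killing fields. Then $(X,g)\mapsto\dv_{g_0}k(X,g)$ is a $C^1$ map into the $C^{N-1,1/2}$ fields with the same orthogonality. Its derivative in $X$ at $(0,g_0)$ is the isomorphism $\dv_{g_0}\cL$. The implicit function theorem gives a zero $X$ with norm at most $C\|g-g_0\|_{C^{N+3}}$. It is smooth by elliptic regularity.
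\qed

\section{Appendix B: The form $P_o$ on polynomials}

Let $H\in\cV'$ and $z=(0,\lambda)$. Then $H\nabla U_z=0$ and $x_a\partial_bH_{ac}=-H_{bc}$. Integrating by parts with these relations, we get
\begin{gather*}
A^2_H(U_z,U_z)=c_n\int\big(\tfrac12|\dv H|^2-\tfrac14|\partial H|^2\big)U_z^2,\\
A^1_H(U_z,\varphi)=c_n\int(\partial_a\partial_bH_{ab})\,U_z\varphi .
\end{gather*}
Hence $v^{(s)}=v_o(H^{(s)})$ solves
$$
\Delta v^{(s)}+n(n+2)U^{\frac4{n-2}}v^{(s)}=c_n(\partial_a\partial_bH^{(s)}_{ab})\,U .
$$
Up to an element of $K_o$, which does not affect the integrals below, this is the correction term of \cite{KMS}. Put
$$
q_{st}=\tfrac14\,\partial_cH^{(s)}_{ab}\,\partial_cH^{(t)}_{ab}-\tfrac12\,\partial_bH^{(s)}_{ab}\,\partial_cH^{(t)}_{ac}.
$$
By scaling,
$$
E_{(0,\lambda)}(H)=c_n\sum_{s,t}\lambda^{s+t}\int_{\R^n}\Big(q_{st}\,U^2-(\partial_a\partial_bH^{(s)}_{ab})\,Uv^{(t)}\Big).
$$
For $l<n-2$, another integration by parts gives
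$$
l\int_0^\infty\frac{r^{l+n-3}\,dr}{(1+r^2)^{n-2}}=(n-2)\,\gamma_l,\qquad\mbox{where}\quad\gamma_l=\int_0^\infty\frac{(r^2-1)\,r^{l+n-3}}{(1+r^2)^{n-1}}\,dr .
$$
Therefore
$$
\frac{P_o(H)}{2c_n}=\frac{n-2}2\sum_{s,t}\gamma_{s+t}\int_{S^{n-1}}q_{st}\;-\;\sum_{s,t}s\int_{\R^n}(\partial_a\partial_bH^{(s)}_{ab})\,Uv^{(t)} .
$$
Up to a positive factor, the right side is the Pohozaev quadratic form of \cite{KMS}, restricted to degrees less than $\frac{n-2}2$. It is shown in the Appendix of that paper to be positive definite for $n\le24$.

\end{document}
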